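\documentclass[12pt, letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1truein]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand{\emptyset}{\varnothing}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\seq}{\subseteq}
\newcommand{\Ent}{\operatorname{H}}
\newcommand{\subw}{\operatorname{subw}}
\newcommand{\entw}{\operatorname{entw}}
\newcommand{\wid}{\operatorname{width}}
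\newcommand{\cube}{\{0,1\}^d}

\title{Almost entropic polymatroids and\\ joins faster than submodular width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A join query is described by a hypergraph $\mc H$, and its input consists of one relation with at most $N$ tuples for each edge. Without fast matrix multiplication, the best general bound on the time needed to decide whether the join is non-empty is $N^{\subw(\mc H)+o(1)}$, where $\subw$ is Marx's submodular width.

We show that this exponent can be beaten by an unbounded factor. We construct a class of hypergraphs on which even the number of solutions can be computed in time $f(\mc H)\cdot N^{o(\subw(\mc H))}$. The entropic width of these hypergraphs is also $o(\subw(\mc H))$, which answers in the negative the question of whether the two widths always coincide. The main ingredient is a sequence of polymatroids that cannot be approximated by almost entropic ones within any constant factor.
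\end{abstract}

\section{Introduction}

Throughout, $[n]$ stands for $\{1,\ldots,n\}$ and logarithms are binary. For a finite set $V$, the elements of $\N^V$ are called \emph{assignments}. The restriction of an assignment $F$ to $A\seq V$ is denoted by $\pi_A(F)$. For $\mc F\seq\N^V$ we put $\pi_A(\mc F)=\{\pi_A(F):F\in\mc F\}$. The letter $f$ denotes a computable function that may change from one statement to another.

This paper concerns the evaluation of joins, a basic problem of database theory and constraint satisfaction.

\begin{definition}
A \emph{hypergraph} on a finite set $V$ is a family $\mc H$ of non-empty subsets of $V$, called \emph{edges}, whose union is $V$. For $N\ge2$, an \emph{$N$-instance} of $\mc H$ consists of explicitly listed families $\mc F_e\seq\N^e$ with $|\mc F_e|\le N$, one for each $e\in\mc H$. A \emph{solution} is an assignment $F\in\N^V$ such that $\pi_e(F)\in\mc F_e$ for all $e\in\mc H$.
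\end{definition}

The hypergraph is treated as a parameter, and the aim is to make the exponent of $N$ in the running time as small as possible. Yannakakis~\cite{Yan81} gave an essentially linear algorithm for acyclic hypergraphs. Other hypergraphs are reduced to this case by means of tree decompositions, as in the work of Grohe and Marx~\cite{GM14}. Marx~\cite{Marx13} discovered that it pays to split an instance into parts and to choose a separate decomposition for each part. The resulting parameter is defined in terms of \emph{polymatroids}, that is, monotone submodular functions $g:2^V\to\R$ with $g(\emptyset)=0$.

\begin{definition}[\cite{Marx13}]
A \emph{tree decomposition} of $\mc H$ is a finite tree $T$ together with \emph{bags} $\chi(t)\seq V$, $t\in T$, such that every edge of $\mc H$ lies in a bag and, for each $x\in V$, the nodes whose bags contain $x$ form a subtree. For a polymatroid $g$ on $V$, let
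\[
\wid(\mc H,g)=\min_{(T,\chi)}\ \max_{t\in T}\ g(\chi(t)).
\]
We call $g$ \emph{edge-dominated} if $g(e)\le1$ for all $e\in\mc H$. The \emph{submodular width} $\subw(\mc H)$ is the maximum of $\wid(\mc H,g)$ over all edge-dominated polymatroids $g$.
\end{definition}

\begin{theorem}[Marx~\cite{Marx13}; Abo Khamis, Ngo and Suciu~\cite{ANS17}]\label{thrm:known}
The existence of a solution can be decided in time $f(\mc H)\cdot N^{\subw(\mc H)}(\log N)^{f(\mc H)}$. Unless the Exponential Time Hypothesis fails, it cannot be decided in time $f(\mc H)\cdot N^{o(\subw(\mc H)^{1/4})}$ on any recursively enumerable class of unbounded submodular width.
\end{theorem}

The lower bound and an algorithm with exponent $O(\subw(\mc H))$ are due to Marx. The exponent $\subw(\mc H)$ is attained by the PANDA algorithm of~\cite{ANS17}; see the recent tutorial~\cite{ANS26}.

Theorem~\ref{thrm:known} leaves open whether the submodular width gives the right exponent, even up to a constant factor. For graphs, the corresponding problem is Marx's question ``Can you beat treewidth?''~\cite{Marx10}, and he conjectured that no class admits an exponent sublinear in the treewidth. Conditional lower bounds matching the exponent $\subw(\mc H)$ are known for several families of hypergraphs, either for combinatorial algorithms or for the weighted and listing versions of the problem~\cite{FKZ23,BG25}. Fast matrix multiplication lowers the exponent of the decision problem for some hypergraphs~\cite{AHS25}, but by a bounded factor in all examples that we know.

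Our starting point is a recent paper of Kupavskii and Terekhov~\cite{KT26} on families with restricted intersections. They pass from a family to the entropies of a uniformly random member, and prove that the extremal exponent is an optimum over \emph{almost entropic} polymatroids, the limits of entropy functions of random vectors. The optimum over all polymatroids is only a relaxation, and the V\'amos matroid shows that it can be too large. For the number of solutions of a join under functional dependencies, this point of view appears in~\cite{GLVV12,GT17,ANS17}. The submodular width is a relaxation of the same kind, and the parameter that it relaxes is the following.

\begin{definition}[\cite{ANS17,FKZ24}]
The \emph{entropic width} $\entw(\mc H)$ is the maximum of $\wid(\mc H,h)$ over all edge-dominated almost entropic polymatroids $h$.
\end{definition}

Clearly, $\entw(\mc H)\le\subw(\mc H)$. Fan, Koutris and Zhao~\cite{FKZ24} showed that the entropic width governs the worst-case size of semiring circuits for joins. It has been open whether the two widths differ on any hypergraph. The closest result is in~\cite{ANS17}, where the polymatroid and entropic bounds on the output size of a disjunctive datalog rule are separated by a factor of about $1.03$ in the exponent.

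We show that the ratio of the two widths is unbounded, and that an algorithm can exploit this.

\begin{theorem}\label{thrm:main}
There is a computable sequence of hypergraphs $\mc H_0,\mc H_1,\ldots$ such that $\subw(\mc H_j)\to\infty$ and
\[
\entw(\mc H_j)=O\!\left(\frac{\subw(\mc H_j)}{(\log\log\subw(\mc H_j))^{1/1000}}\right).
\]
Moreover, a deterministic algorithm counts the solutions of any $N$-instance of $\mc H_j$ in time $f(\mc H_j)\cdot N^{O(\entw(\mc H_j))}$. The implied constants are absolute.
\end{theorem}

In particular, the fourth root in Theorem~\ref{thrm:known} cannot be replaced by a linear function.

\begin{corollary}\label{corollary:beat}
There is a recursively enumerable class of hypergraphs of unbounded submodular width on which the solutions can be counted in time $f(\mc H)\cdot N^{o(\subw(\mc H))}$.
\end{corollary}

If every polymatroid were within a constant factor of an almost entropic one, then the two widths would have the same order. Any proof of Theorem~\ref{thrm:main} therefore has to rule this out, and we do so in the following form.

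\begin{theorem}\label{thrm:distortion}
For infinitely many $n$ there is a polymatroid $g$ on $[n]$ with the following property. If $C\ge1$ and an almost entropic polymatroid $h$ satisfies $g(A)/C\le h(A)\le g(A)$ for all $A\seq[n]$, then $C\ge(\log n)^{1/500}$.
\end{theorem}

The proofs have two further consequences.
\begin{itemize}
\item The algorithm uses no matrix multiplication. Within the same time it evaluates sums of products over any commutative semiring, which includes finding the minimum weight of a solution. After the same preprocessing, it lists all solutions with constant delay; see Section~\ref{sec:upper}.
\item For disjunctive datalog rules with cardinality constraints only, the exponent given by the polymatroid bound can exceed the one given by the entropic bound by an arbitrarily large factor; see Section~\ref{sec:systems} and Corollary~\ref{corollary:systems}.
\end{itemize}

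\paragraph{Proof method}
We look for an information inequality of the form $\sum_S\Ent(\xi_S)\le\sum_E\Ent(\xi_E)$ that some polymatroid violates by a large factor. The Zhang--Yeung inequality gives the factor $34/33$. Such inequalities are easy to compose: the sets $S$ in one layer of copies serve as the sets $E$ in the next. The difficulty is to compose the polymatroids, because gluing all the copies imposes too many dependencies.

We glue along a bipartite graph of large girth and allow only boundedly many outer copies to take part in any computation of the rank. Amplification along such graphs was used for network coding by Braverman, Garg and Schvartzman~\cite{BGS17}. The gluing formula is that of a contracted principal extension~\cite{MC16}, and the way we truncate it follows Balcan and Harvey~\cite{BH18}.

To obtain a hypergraph, we place a copy of the resulting inequality at every point of a discrete cube and assign one set $S$ to each direction. For the polymatroid, every balanced cut of the cube is expensive. For an actual instance, we list the local solutions at each point and, as in~\cite[Theorem~4.1]{KT26}, apply the inequality to a uniformly random one. This shows that an average direction is cheap to cut.

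\paragraph{Proof structure}
We first show that the violation factor can be almost squared (Theorem~\ref{thrm:squaring}), which gives Theorem~\ref{thrm:distortion}. We then turn a violation factor $\gamma$ into a hypergraph with $\subw(\mc H)=\Omega(\sqrt\gamma\,\Lambda)$ and $\entw(\mc H)=\Theta(\Lambda)$ for a certain number $\Lambda$ (Theorems~\ref{thrm:lower} and~\ref{thrm:entw}). Finally, we count the solutions in time $f(\mc H)\cdot N^{O(\Lambda)}$ (Theorem~\ref{thrm:algorithm}).

\paragraph{Paper structure}
Section~\ref{sec:prelim} states the known results that we use. Section~\ref{sec:systems} defines gap systems and gives the initial example, and Section~\ref{sec:amplification} amplifies its gap. In Section~\ref{sec:lower}, we construct the hypergraphs and bound their widths from below. In Section~\ref{sec:upper}, we bound the entropic width from above, describe the algorithm and finish the proof of Theorem~\ref{thrm:main}. Section~\ref{sec:discussion} lists the questions that remain.

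\section{Preliminaries}\label{sec:prelim}

\subsection{Entropy and polymatroids}

All random variables take finitely many values. For a random vector $\xi=(\xi_u)_{u\in U}$ and $A\seq U$, we write $\xi_A=(\xi_u)_{u\in A}$.

\begin{definition}
A function $h:2^U\to\R$ is \emph{entropic} if $h(A)=\Ent(\xi_A)$ for some random vector $\xi$ and all $A\seq U$, where $\Ent$ is the Shannon entropy. It is \emph{almost entropic} if it is a pointwise limit of entropic functions.
\end{definition}

Almost entropic functions are polymatroids~\cite{Fuj78}. By continuity, they satisfy every linear inequality that holds for entropic functions. We use one inequality that fails for general polymatroids. In it, $AB$ abbreviates $A\cup B$.

\begin{theorem}[Zhang and Yeung, \cite{ZY98}]\label{thrm:ZY}
Let $h$ be an almost entropic function on $U$ and let $A,B,C,D\seq U$. Then
\begin{multline*}
2h(A)+2h(B)+h(C)+h(CD)+4h(ABC)+h(ABD)\\
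\le 3h(AB)+3h(AC)+3h(BC)+h(AD)+h(BD).
\end{multline*}
\end{theorem}

This is the expanded form of the inequality
\[
2I(A;B)\le I(C;D)+I(C;AB)+3I(A;B\mid C)+I(A;B\mid D).
\]

\begin{definition}[\cite{Oxley}]
Let $A,B,C,D$ be disjoint two-element sets. The \emph{V\'amos matroid} on their union gives rank $3$ to the five sets $AB,AC,AD,BC,BD$ and rank $\min(|X|,4)$ to every other set $X$.
\end{definition}

Like every matroid rank function, this function is a polymatroid.

\subsection{Tree decompositions}

The next two facts are standard; see~\cite[Chapter~12]{Diestel}.

\begin{proposition}\label{prop:td}
Let $(T,\chi)$ be a tree decomposition of $\mc H$.
\begin{enumerate}
\item If every two elements of a set $K\seq V$ lie in a common edge, then $K$ lies in a bag.
\item Let $t\in T$ and $x\in V\setminus\chi(t)$. Then all nodes whose bags contain $x$ lie in one component of $T-t$. Two elements of $V\setminus\chi(t)$ that lie in a common edge give the same component.
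\end{enumerate}
\end{proposition}

Running times refer to the RAM model in which an input value occupies one word. We use the usual dynamic programming over a tree.

\begin{theorem}[\cite{Yan81,AM00}]\label{thrm:DP}
Let $(T,\chi)$ be a tree decomposition of a hypergraph on $V$, and let $m\ge2$. Suppose that for each $t\in T$ we are given a list $\mc G_t\seq\N^{\chi(t)}$ of at most $m$ assignments. Then the number of $F\in\N^V$ with $\pi_{\chi(t)}(F)\in\mc G_t$ for all $t$ can be computed in time $f(|V|+|T|)\cdot m\log m$.
\end{theorem}

\subsection{Graphs of large girth}

\begin{theorem}[\cite{LU95,FLSUW95}]\label{thrm:girth}
Let $k\ge3$ be odd, let $r$ be a prime power and let $1\le d_1,d_2\le r$. There is a bipartite graph with non-empty parts and at most $2r^k$ vertices that has no cycle of length less than $k+5$, and in which all degrees equal $d_1$ in one part and $d_2$ in the other.
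\end{theorem}

These graphs are obtained from the explicit graphs $D(k,r)$ of~\cite{LU95} by restricting the first coordinate of the vertices in each part.

\subsection{The discrete cube}

For $v\in\cube$ and $i\in[d]$, let $v^i$ be the point obtained from $v$ by changing its $i$-th coordinate.

\begin{theorem}[Talagrand, {\cite[Theorem~1.1]{Tal93}}]\label{thrm:Talagrand}
There is an absolute constant $c_0\in(0,1]$ such that, for every $d\ge1$ and every $\mc A\seq\cube$ of density $\mu=|\mc A|/2^d$,
\[
\sum_{v\in\mc A}\sqrt{\bigl|\{i\in[d]:v^i\notin\mc A\}\bigr|}\ \ge\ c_0\,\mu(1-\mu)\,2^d.
\]
\end{theorem}

\section{Gap systems}\label{sec:systems}

A \emph{list} of sets may contain repetitions, and its entries are counted with multiplicity.

\begin{definition}\label{def:system}
Let $s\ge1$ be an integer and let $\alpha,b>0$. An \emph{$(s,\alpha,b)$-system} is a tuple $(U,\mc E,\mc S,g)$, where $U$ is a finite set, $g$ is a polymatroid on $U$, and $\mc E,\mc S$ are non-empty lists of non-empty subsets of $U$ with $|\mc E|=b|\mc S|$, such that
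\begin{enumerate}
\item\label{cond:ineq} $\sum_{S\in\mc S}h(S)\le\sum_{E\in\mc E}h(E)$ for every almost entropic $h$ on $U$;
\item\label{cond:E} the entries of $\mc E$ cover $U$, and $g(E)\le1$ for every $E\in\mc E$;
\item\label{cond:S} every $S\in\mc S$ has exactly $s$ elements, and $g(X)\ge\alpha|X|$ for all $X\seq S$.
\end{enumerate}
The \emph{gap} of the system is $\alpha s/b$, and its \emph{size} is $\max(|U|,|\mc E|,|\mc S|)$.
\end{definition}

By Condition~\ref{cond:E}, we have $g(\{u\})\le1$ for all $u\in U$, and so $\alpha\le1$.

To see what the gap measures, maximize $\min_{S\in\mc S}h(S)$ subject to $h(E)\le1$ for all $E\in\mc E$. Over polymatroids the maximum is at least $\alpha s$, while over almost entropic functions it is at most $b$. In the language of~\cite{ANS17}, these two maxima are the exponents in the polymatroid and entropic bounds for the disjunctive rule with body $\mc E$ and head $\mc S$.

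Our initial system is essentially the example of~\cite{ANS17} that separates these two bounds.

\begin{proposition}\label{prop:base}
There is a $(4,\frac13,\frac{22}{17})$-system of size $22$. Its gap is $\frac{34}{33}$.
\end{proposition}
\begin{proof}
Take the direct sum of two V\'amos matroids, on $ABCD$ and on $A'B'C'D'$. Let $U$ be its ground set, which has $16$ elements, and let $g$ be one third of its rank function.

Add the inequalities of Theorem~\ref{thrm:ZY} for the two copies. The right-hand side has $22$ terms, each corresponding to a set of rank $3$. These sets cover $U$ and form the list $\mc E$.

On the left-hand side, use $h(A)+h(A')\ge h(AA')$, and do the same for $B$ and $C$. This gives five terms, corresponding to $AA',AA',BB',BB',CC'$. Each copy contributes six more terms, corresponding to $CD$, to $ABC$ four times, and to $ABD$. By monotonicity, we may replace $ABC$ by its subset consisting of $A$, one element of $B$ and one element of $C$, and similarly for $ABD$. We obtain $17$ independent sets with four elements each, and they form the list $\mc S$.
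\end{proof}

\section{Amplification via graphs of large girth}\label{sec:amplification}

The next theorem turns a gap $\gamma$ into the gap $\gamma^2/1.01$.

\begin{theorem}\label{thrm:squaring}
If there is an $(s,\alpha,b)$-system of size $M\ge2$, then there is an $(s^2,\alpha^2/1.01,b^2)$-system of size at most $M^{1000s^2}$.
\end{theorem}
\begin{proof}
Let $(U,\mc E,\mc S,g)$ be the given system. Put $\theta=1/100$ and $\tau=100s^2$.

Apply Theorem~\ref{thrm:girth} with $k=4\tau+1$ and with $r$ a power of two between $M$ and $2M$. We obtain a bipartite graph with parts $P$ and $Q$ and no cycle of length at most $4\tau$, in which the vertices of $P$ have degree $|\mc S|$ and the vertices of $Q$ have degree $|\mc E|$. Give every edge $pq$, where $p\in P$ and $q\in Q$, two labels $S(pq)\in\mc S$ and $E(pq)\in\mc E$. We do this so that the first labels at each $p\in P$ run through the list $\mc S$, and the second labels at each $q\in Q$ run through the list $\mc E$. Enumerate the elements of $S(pq)$ as $x_1(pq),\ldots,x_s(pq)$.

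\medskip\noindent\emph{The new lists.}
We place one copy of $U$ at each vertex of $P$ and $s$ copies at each vertex of $Q$:
\[
U_p=\{p\}\times U,\qquad U_q=\{q\}\times[s]\times U,\qquad U'=\bigsqcup_{z\in P\cup Q}U_z.
\]
A \emph{link} is a pair $\ell=(pq,j)$, where $pq$ is an edge of the graph and $j\in[s]$. Its \emph{anchor} is the element $(p,x_j(pq))$ of $U_p$. Define
\[
Z(\ell)=\{(p,x_j(pq))\}\cup\bigl(\{q\}\times\{j\}\times E(pq)\bigr),\qquad t(\ell)=g(E(pq))\le1.
\]
For a set $Y$ of links, let $Z(Y)=\bigcup_{\ell\in Y}Z(\ell)$ and $t(Y)=\sum_{\ell\in Y}t(\ell)$. Let $P(Y)$ be the set of those $p\in P$ for which $U_p$ contains the anchor of a link in $Y$.

For $p\in P$ and $A\seq U$, let $Y(p,A)$ be the set of links with anchor in $\{p\}\times A$, and put
\[
B(p,A)=(\{p\}\times A)\cup Z(Y(p,A)).
\]
It follows from the definitions that
\begin{equation}\label{eq:blocks}
B(p,A)=\bigcup_{x\in A}B(p,\{x\})\qquad\text{and}\qquad \{q\}\times[s]\times E(pq)\seq B(p,S(pq)).
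\end{equation}
The new lists are
\[
\mc E'=\bigl(B(p,E)\bigr)_{p\in P,\,E\in\mc E},\qquad \mc S'=\bigl(\{q\}\times[s]\times S\bigr)_{q\in Q,\,S\in\mc S}.
\]

Counting the edges of the graph gives $|P||\mc S|=|Q||\mc E|$, and hence $|\mc E'|=b^2|\mc S'|$. Every entry of $\mc S'$ has $s^2$ elements. Since $\mc E$ covers $U$, every element of every $U_q$ lies in some $Z(\ell)$, and every element of every $U_p$ lies in some $\{p\}\times E$. Thus $\mc E'$ covers $U'$. As $s\le M$, each of $|U'|,|\mc E'|,|\mc S'|$ is at most
\[
2(2M)^{400s^2+1}\cdot sM\le M^{800s^2+5}\le M^{1000s^2}.
\]

\medskip\noindent\emph{The inequality.}
Let $h$ be an almost entropic function on $U'$. A tuple of random variables is again a random variable. Hence the functions $A\mapsto h(\{q\}\times[s]\times A)$ and, by~\eqref{eq:blocks}, $A\mapsto h(B(p,A))$ are almost entropic on $U$. Applying Condition~\ref{cond:ineq} to them and using the inclusion in~\eqref{eq:blocks}, we get
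\begin{align*}
\sum_{q\in Q}\sum_{S\in\mc S}h(\{q\}\times[s]\times S)
&\le\sum_{pq}h(\{q\}\times[s]\times E(pq))\\
&\le\sum_{pq}h(B(p,S(pq)))
\le\sum_{p\in P}\sum_{E\in\mc E}h(B(p,E)),
\end{align*}
where $pq$ runs over the edges of the graph. This is Condition~\ref{cond:ineq} for the new lists.

\medskip\noindent\emph{The polymatroid.}
For $X\seq U'$, let $X_p=\{u:(p,u)\in X\}$ and $X_{q,j}=\{u:(q,j,u)\in X\}$. The function
\[
G(X)=\frac{1+\theta}{\alpha}\sum_{p\in P}g(X_p)+\sum_{q\in Q}\sum_{j\in[s]}g(X_{q,j})
\]
is a polymatroid on $U'$, and $G(X)=\sum_{z\in P\cup Q}G(X\cap U_z)$. For $X\seq U'$ and a set $Y$ of links, define
\[
\delta(X,Y)=G(X\cup Z(Y))-t(Y).
\]
The set $(X\cap X')\cup Z(Y\cap Y')$ is contained in both $X\cup Z(Y)$ and $X'\cup Z(Y')$. Since $G$ is monotone and submodular and $t$ is additive, this gives
\begin{equation}\label{eq:delta}
\delta(X\cup X',Y\cup Y')+\delta(X\cap X',Y\cap Y')\le\delta(X,Y)+\delta(X',Y').
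\end{equation}
For large $Y$, the value $\delta(X,Y)$ may be negative. The girth prevents this for small $Y$.

\begin{claim}\label{claim:forest}
Let $Y$ be a set of links with $|P(Y)|\le2\tau$. Then, for all $X\seq U'$ and $q_0\in Q$,
\[
\delta(X,Y)\ge G(X\cap U_{q_0})+\theta|P(Y)|.
\]
\end{claim}
\begin{proof}
Consider the subgraph formed by the vertex $q_0$ and the edges that carry a link of $Y$. A cycle in it would have at most $2\tau$ vertices in $P$, and so length at most $4\tau$. Hence the subgraph is a forest. Root each component at a vertex of $Q$, taking $q_0$ as the root of its own component.

For a non-root vertex $z$, let $Y_z$ be the set of links of $Y$ on the edge that leads from $z$ towards the root. The sets $Y_z$ are non-empty and partition $Y$. Denote the edge carrying $Y_z$ by $pq$. There are two cases.

If $z=q$, then the links of $Y_z$ have distinct indices $j$, so they meet distinct copies of $U$ inside $U_q$. Therefore
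\[
G(Z(Y_z)\cap U_z)=|Y_z|\cdot g(E(pq))=t(Y_z).
\]
If $z=p$, then the anchors of these links are $|Y_z|$ distinct elements of $\{p\}\times S(pq)$. By Condition~\ref{cond:S},
\[
G(Z(Y_z)\cap U_z)\ge(1+\theta)|Y_z|\ge t(Y_z)+\theta.
\]
No vertex of $P(Y)$ is a root. Summing over $q_0$ and all non-root vertices, we obtain
\[
G(X\cup Z(Y))\ge G(X\cap U_{q_0})+t(Y)+\theta|P(Y)|.\qedhere
\]
\end{proof}

Call a set $Y$ of links \emph{small} if $|P(Y)|\le\tau$, and define
\[
g_0(X)=\min\Bigl(s^2,\ \min_{Y\text{ small}}\delta(X,Y)\Bigr).
\]

\begin{claim}
The function $g_0$ is a polymatroid on $U'$.
\end{claim}
\begin{proof}
We have $\delta(\emptyset,\emptyset)=0$, and $\delta(\emptyset,Y)\ge0$ for small $Y$ by Claim~\ref{claim:forest}. Thus $g_0(\emptyset)=0$. Since $\delta$ is monotone in $X$, so is $g_0$.

To check submodularity, fix $X,X'\seq U'$. If $g_0(X)=s^2$, then $g_0(X\cup X')\le g_0(X)$ and $g_0(X\cap X')\le g_0(X')$, and we are done. The case $g_0(X')=s^2$ is symmetric. So assume that $g_0(X)=\delta(X,Y)$ and $g_0(X')=\delta(X',Y')$ with $Y$ and $Y'$ small.

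The set $Y\cap Y'$ is small, and hence $g_0(X\cap X')\le\delta(X\cap X',Y\cap Y')$. We also have
\[
g_0(X\cup X')\le\delta(X\cup X',Y\cup Y').
\]
This holds by definition if $Y\cup Y'$ is small. Otherwise $\tau<|P(Y\cup Y')|\le2\tau$, and by Claim~\ref{claim:forest} the right-hand side is at least $\theta\tau=s^2$. Submodularity now follows from~\eqref{eq:delta}.
\end{proof}

It remains to evaluate $g_0$ on the new lists. Let $p\in P$ and $E\in\mc E$. The set $Y=Y(p,E)$ is small, and $Z(Y)\seq B(p,E)$. The set $B(p,E)$ is the union of $\{p\}\times E$ and the sets $\{q\}\times\{j\}\times E(pq)$ with $(pq,j)\in Y$. By subadditivity,
\[
g_0(B(p,E))\le G(B(p,E))-t(Y)\le\frac{1+\theta}{\alpha}\,g(E)\le\frac{1+\theta}{\alpha}.
\]
Next, let $X\seq\{q\}\times[s]\times S$ with $q\in Q$ and $S\in\mc S$. Condition~\ref{cond:S} gives $G(X)\ge\alpha|X|$, and $\alpha|X|\le s^2$ because $\alpha\le1$. By Claim~\ref{claim:forest} with $q_0=q$,
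\[
g_0(X)\ge\min(s^2,G(X))\ge\alpha|X|.
\]
Hence $\bigl(U',\mc E',\mc S',\frac{\alpha}{1+\theta}g_0\bigr)$ is an $(s^2,\alpha^2/1.01,b^2)$-system.
\end{proof}

\begin{corollary}\label{corollary:systems}
For every $j\ge0$ there is an $(s_j,\alpha_j,b_j)$-system with $s_j=4^{2^j}$ and $b_j\ge1$ whose gap $\gamma_j$ and size $M_j$ satisfy
\[
\gamma_j\ge1.02^{2^j}\ge(\log M_j)^{1/500}.
\]
Its ground set and its two lists can be computed from $j$.
\end{corollary}
\begin{proof}
Start from Proposition~\ref{prop:base} and apply Theorem~\ref{thrm:squaring} $j$ times. Every step is effective. We get $s_j=4^{2^j}$, $b_j=(22/17)^{2^j}$ and
\[
\frac{\gamma_j}{1.01}=\left(\frac{34}{33\cdot1.01}\right)^{2^j}\ge1.02^{2^j}.
\]
Further, $\log M_0<2^3$ and $\log M_i\le2^{10}s_i\log M_{i-1}$ for $i\ge1$. Since $s_1\cdots s_j\le2^{4\cdot2^j}$,
\[
\log M_j\le2^{3+10j+4\cdot2^j}\le2^{12\cdot2^j}.
\]
The statement follows because $1.02^{500}>2^{12}$.
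\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:distortion}]
Take the system $(U,\mc E,\mc S,g)$ of Corollary~\ref{corollary:systems} and put $n=|U|$, so that $s_j\le n\le M_j$. If $h$ is almost entropic and $g/C\le h\le g$, then
\[
\frac{\alpha_js_j}{C}\,|\mc S|\le\sum_{S\in\mc S}h(S)\le\sum_{E\in\mc E}h(E)\le b_j|\mc S|.
\]
Thus $C\ge\gamma_j\ge(\log n)^{1/500}$.
\end{proof}

\section{Lower bound via isoperimetry}\label{sec:lower}

In this section and the next, we fix an $(s,\alpha,b)$-system $(U,\mc E,\mc S,g)$ with $b\ge1$. Let $M$ be its size and $\gamma$ its gap. Put
\[
d=M|\mc S|,\qquad w=\lceil b\rceil,\qquad\Lambda=2^dw.
\]
Let $S_1,\ldots,S_d$ be the list $\mc S$ repeated $M$ times. Take pairwise disjoint $w$-element sets $W_1,\ldots,W_d$ that are disjoint from $U$, and define
\[
K=U\cup W_1\cup\ldots\cup W_d,\qquad K_i=S_i\cup W_i.
\]
Since $|U|\le M\le d$, we have
\begin{equation}\label{eq:K}
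|K|\le2dw\le\Lambda.
\end{equation}

\begin{definition}\label{def:H}
The hypergraph $\mc H$ of the system has vertex set $V=\cube\times K$. For every $v\in\cube$ it has the following edges:
\begin{enumerate}
\item the sets $\{v\}\times E$ with $E\in\mc E$;
\item all two-element subsets of $\{v\}\times K$;
\item the pairs $\{(v,x),(v^i,y)\}$ with $i\in[d]$, $x\in K_i$ and $y\in K$.
\end{enumerate}
We call $\{v\}\times K$ a \emph{cell} and $\{v\}\times K_i$ a \emph{port}.
\end{definition}

For $X\seq V$ and $v\in\cube$, let
\[
X_v=\{x\in K:(v,x)\in X\},\qquad I_v(X)=\{i\in[d]:K_i\seq X_v\}.
\]
The next lemma says that some bag must contain many ports. We put $c_1=3c_0/16$, where $c_0$ is the constant of Theorem~\ref{thrm:Talagrand}.

\begin{lemma}\label{lemma:bag}
Every tree decomposition of $\mc H$ has a bag $X$ with
\[
\sum_{v\in\cube}\sqrt{|I_v(X)|}\ge c_12^d.
\]
\end{lemma}
\begin{proof}
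Let $(T,\chi)$ be a tree decomposition. By Proposition~\ref{prop:td}, for each $v$ we can choose a node $t_v$ whose bag contains the cell $\{v\}\times K$. Let $t$ be a node that minimizes the sum of the distances to the nodes $t_v$. Each component of $T-t$ contains $t_v$ for at most $2^{d-1}$ points $v$, since otherwise a step into that component would decrease the sum. Put $X=\chi(t)$.

Call $v$ \emph{full} if $X_v=K$. If at least $2^d/4$ points are full, then the inequality holds, because $c_1\le1/4$. Assume that there are fewer.

If $v$ is not full, then $t_v\ne t$. Divide the points that are not full into classes according to the component of $T-t$ that contains $t_v$. Start from the set of full points and add classes one at a time until the density reaches $1/4$. Each class has density at most $1/2$, so the resulting set $\mc A$ has density between $1/4$ and $3/4$.

We show that $i\in I_v(X)$ whenever $v\in\mc A$ and $v^i\notin\mc A$. Suppose instead that $(v,x)\notin X$ for some $x\in K_i$. Then $v$ is not full. The point $v^i$ is not full either, so $(v^i,y)\notin X$ for some $y\in K$. The vertices $(v,x)$ and $(v^i,y)$ form an edge. By Proposition~\ref{prop:td}, the nodes $t_v$ and $t_{v^i}$ lie in the same component of $T-t$. Thus $v$ and $v^i$ belong to the same class, which contradicts the choice of $\mc A$.

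The lemma now follows from Theorem~\ref{thrm:Talagrand} applied to $\mc A$.
\end{proof}

\begin{theorem}\label{thrm:lower}
We have
\[
\subw(\mc H)\ge\frac{c_1}{2}\sqrt\gamma\,\Lambda\qquad\text{and}\qquad\entw(\mc H)\ge\frac{c_1}{2}\Lambda.
\]
\end{theorem}
\begin{proof}
Define two polymatroids on $V$ by
\[
h_1(X)=\frac12\sum_{v\in\cube}|X_v\setminus U|,\qquad g_1(X)=h_1(X)+\frac12\sum_{v\in\cube}g(X_v\cap U).
\]
Both are at most $1/2$ on singletons and on the edges $\{v\}\times E$. All other edges are pairs, so both polymatroids are edge-dominated. The function $h_1$ is entropic, since it is realized by independent random variables of entropy $0$ or $1/2$.

Fix a tree decomposition and let $X$ be the bag from Lemma~\ref{lemma:bag}. Then
\[
h_1(X)\ge\frac w2\sum_v|I_v(X)|\ge\frac w2\sum_v\sqrt{|I_v(X)|}\ge\frac{c_1}{2}\Lambda.
\]
If $I_v(X)\ne\emptyset$, then $X_v$ contains an entry of $\mc S$, and so $g(X_v\cap U)\ge\alpha s=\gamma b\ge\gamma w/2$. The contribution of such a point $v$ to $g_1(X)$ is therefore at least
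\[
\frac12\left(w|I_v(X)|+\frac{\gamma w}{2}\right)\ge w\sqrt{\frac{\gamma|I_v(X)|}{2}}.
\]
Summing over $v$ gives $g_1(X)\ge c_1\sqrt{\gamma/2}\,\Lambda$.
\end{proof}

\section{Upper bound via entropic vectors}\label{sec:upper}

For entropic vectors, the ports of a cell are small on average.

\begin{proposition}\label{prop:ports}
Let $h$ be an almost entropic function on $K$ and let $\lambda\ge0$. Suppose that $h(E)\le\lambda$ for all $E\in\mc E$ and $h(\{x\})\le\lambda$ for all $x\in K$. Then
\[
\sum_{i\in[d]}h(K_i)\le2dw\lambda.
\]
\end{proposition}
\begin{proof}
By Condition~\ref{cond:ineq}, we have $\sum_ih(S_i)\le M|\mc E|\lambda=bd\lambda\le dw\lambda$. By subadditivity, $h(K_i)\le h(S_i)+w\lambda$ for each $i$.
\end{proof}

A bound of this form is enough to find a good tree decomposition, by cutting the cube recursively in the cheapest direction.

\begin{lemma}\label{lemma:dissection}
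Give each port $\{v\}\times K_i$ a cost $c(v,i)\ge0$, and suppose that $\sum_{i\in[d]}c(v,i)\le dL$ for every $v$. Then $\mc H$ has a tree decomposition with fewer than $2^{d+1}$ nodes in which every bag is the union of at most one cell and of ports of total cost at most $4\cdot2^dL$. Every cell is used in this way in some bag.
\end{lemma}
\begin{proof}
We build a rooted binary tree whose nodes are subcubes, starting from $\cube$. Let $C$ be a node with $j\ge1$ free coordinates. The ports of the cells of $C$ have total cost at most $2^jdL$. Hence some free coordinate $i$ satisfies
\[
\sum_{v\in C}c(v,i)\le\frac{2^jdL}{j}.
\]
The children of $C$ are the two subcubes obtained by fixing this coordinate, and we put $\Sigma(C)=C\times K_i$. The leaves of the tree are the points of the cube.

The bag of a non-leaf node $C$ is the union of $\Sigma(C)$ and the sets $\Sigma(C')$ over all ancestors $C'$ of $C$. The bag of a leaf $v$ is the union of the cell $\{v\}\times K$ and the sets $\Sigma(C')$ over all ancestors $C'$ of $v$.

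We check that this is a tree decomposition. If $(v,x)\in\Sigma(C)$, then $C$ is an ancestor of the leaf $v$. So the nodes whose bags contain $(v,x)$ are either the leaf $v$ alone, or the highest such $C$ together with all its descendants. Edges of the first two kinds in Definition~\ref{def:H} lie in the bag of the leaf $v$. Consider an edge $\{(v,x),(v^i,y)\}$ with $x\in K_i$. The lowest node $C$ that contains both $v$ and $v^i$ is split along the coordinate $i$. Hence $(v,x)\in\Sigma(C)$, and the edge lies in the bag of the leaf $v^i$.

Finally, $d/j\le d-j+1$ for $1\le j\le d$. The ports in any bag therefore have total cost at most
\[
\sum_{j=1}^d\frac{2^jdL}{j}\le2^dL\sum_{m\ge0}\frac{m+1}{2^m}=4\cdot2^dL.\qedhere
\]
\end{proof}

\begin{theorem}\label{thrm:entw}
We have $\entw(\mc H)\le9\Lambda$.
\end{theorem}
\begin{proof}
Let $h$ be an edge-dominated almost entropic function on $V$. Every vertex lies in an edge, so $h$ is at most $1$ on singletons. By Proposition~\ref{prop:ports}, the costs $c(v,i)=h(\{v\}\times K_i)$ satisfy the assumption of Lemma~\ref{lemma:dissection} with $L=2w$. By subadditivity and~\eqref{eq:K}, every bag $X$ of the resulting decomposition has $h(X)\le|K|+8\Lambda\le9\Lambda$.
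\end{proof}

A bound on the entropic width does not by itself give an algorithm, since the set of solutions is not known in advance. Our proof, however, uses entropy only inside single cells, and these are small enough for an exhaustive search.

Fix an $N$-instance of $\mc H$. For $v\in\cube$, let $\mc R_v\seq\N^K$ be the family of assignments to the cell $\{v\}\times K$ that satisfy the constraints of all edges inside this cell. Each coordinate takes at most $N$ values on $\mc R_v$, so $|\mc R_v|\le N^{|K|}$. The next lemma is a simple form of the partition into nearly uniform parts used in~\cite{ANSTV07,Marx13}.

\begin{lemma}\label{lemma:partition}
In time $f(\mc H)\cdot N^{|K|}\log^2N$, one can partition $\mc R_v$ into at most $(1+|K|\log N)^{d+1}$ non-empty parts so that every part $\mc P$ satisfies
\[
\prod_{i\in[d]}|\pi_{K_i}(\mc P)|\le N^{5dw}.
\]
\end{lemma}
\begin{proof}
We list $\mc R_v$ by exhaustive search and then work in rounds. Let $\mc R\seq\mc R_v$ be the family of assignments that have not yet been placed in a part, and assume that it is non-empty. For $F\in\mc R$ and $i\in[d]$, let $p_i(F)$ be the proportion of the members of $\mc R$ that agree with $F$ on $K_i$, and put $m_i(F)=\lfloor\log(1/p_i(F))\rfloor$.

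Let $\xi$ be a uniformly random member of $\mc R$. Each $\xi_E$ with $E\in\mc E$ and each $\xi_x$ with $x\in K$ takes at most $N$ values. By Proposition~\ref{prop:ports} with $\lambda=\log N$,
\[
\mathbb E\sum_{i\in[d]}m_i(\xi)\le\sum_{i\in[d]}\Ent(\xi_{K_i})\le2dw\log N.
\]
By Markov's inequality, at least half of the members $F$ of $\mc R$ satisfy $\sum_im_i(F)\le4dw\log N$. We remove these members from $\mc R$ and divide them into parts according to the vector $(m_i(F))_{i\in[d]}$.

Let $\mc P$ be the part with vector $(m_1,\ldots,m_d)$. Every element of $\pi_{K_i}(\mc P)$ is a value of $\xi_{K_i}$ of probability greater than $2^{-m_i-1}$. Hence $|\pi_{K_i}(\mc P)|\le2^{m_i+1}$, and
\[
\prod_{i\in[d]}|\pi_{K_i}(\mc P)|\le2^dN^{4dw}\le N^{5dw}.
\]
There are at most $1+|K|\log N$ rounds. Each round creates at most $(1+|K|\log N)^d$ parts and is carried out by sorting $\mc R$ at most $d+1$ times.
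\end{proof}

\begin{theorem}\label{thrm:algorithm}
The solutions of an $N$-instance of $\mc H$ can be counted in time $f(\mc H)\cdot N^{22\Lambda}$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lemma:partition} to every cell. A \emph{selection} is a choice of one part $\mc P_v$ of $\mc R_v$ for each $v\in\cube$. A solution \emph{agrees} with the selection if its restriction to each cell $\{v\}\times K$ belongs to $\mc P_v$. Every solution agrees with exactly one selection, so it suffices to count the solutions separately for each selection and add the results.

Fix a selection. The costs $c(v,i)=\log_N|\pi_{K_i}(\mc P_v)|$ satisfy the assumption of Lemma~\ref{lemma:dissection} with $L=5w$. Let $(T,\chi)$ be the resulting tree decomposition. Its construction only requires comparing products of the integers $|\pi_{K_i}(\mc P_v)|$.

For $t\in T$, write $\chi(t)$ as a union of ports and at most one cell, as in Lemma~\ref{lemma:dissection}. Let $\mc G_t$ consist of all assignments to $\chi(t)$ such that
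\begin{itemize}
\item the restriction to each of these ports $\{v\}\times K_i$ belongs to $\pi_{K_i}(\mc P_v)$;
\item the restriction to the cell $\{v\}\times K$, if there is one, belongs to $\mc P_v$;
\item the restriction to each edge $e\seq\chi(t)$ belongs to $\mc F_e$.
\end{itemize}
We list $\mc G_t$ by running through the Cartesian product of the families in the first two conditions, and discarding the tuples that are inconsistent or violate the third. By~\eqref{eq:K}, this product has at most
\[
N^{|K|}\cdot N^{4\cdot2^d\cdot5w}\le N^{21\Lambda}
\]
elements.

Every edge lies in a bag, and every cell is used for some bag. Hence an assignment $F\in\N^V$ satisfies $\pi_{\chi(t)}(F)\in\mc G_t$ for all $t$ if and only if it is a solution that agrees with the selection. By Theorem~\ref{thrm:DP}, these solutions can be counted in time $f(\mc H)\cdot N^{21\Lambda}\log N$.

The number of selections is at most $(1+|K|\log N)^{(d+1)2^d}$. A power of $\log N$ whose exponent depends only on $\mc H$ is at most $f(\mc H)\cdot N$, and the theorem follows.
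\end{proof}

The proof writes the set of solutions as a disjoint union of acyclic joins. On each of them, the algorithms of~\cite{Yan81,AM00} also evaluate sums of products over a commutative semiring and, after removing the tuples that do not extend, list the solutions with constant delay. This gives the extensions mentioned in the introduction.

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
Let $\mc H_j$ be the hypergraph of the $j$-th system in Corollary~\ref{corollary:systems}, and let $\Lambda_j$ be the corresponding value of $\Lambda$. The sequence is computable. By Theorems~\ref{thrm:lower} and~\ref{thrm:entw},
\[
\entw(\mc H_j)=\Theta(\Lambda_j)\qquad\text{and}\qquad\subw(\mc H_j)=\Omega(\sqrt{\gamma_j}\,\Lambda_j).
\]
In particular, $\subw(\mc H_j)\to\infty$. Given $\mc H_j$, an algorithm can find $j$ and the cells and ports by generating the sequence. The bound on the running time then follows from Theorem~\ref{thrm:algorithm}.

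It remains to compare $\gamma_j$ with the width. An edge-dominated polymatroid is at most $|V|$ on every set. Using~\eqref{eq:K} together with $d\le M_j^2$ and $w\le M_j$, we get
\[
\subw(\mc H_j)\le|V|\le4^dw\le2^{3M_j^2}.
\]
Thus $\log\log\subw(\mc H_j)=O(\log M_j)$, and Corollary~\ref{corollary:systems} gives
\[
\sqrt{\gamma_j}=\Omega\bigl((\log\log\subw(\mc H_j))^{1/1000}\bigr).\qedhere
\]
\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

\subsection{The size of the saving}

We made no attempt to optimize the constants, and the hypergraphs $\mc H_j$ are far too large for practical use. One logarithm in Theorem~\ref{thrm:main} comes from the size of the graphs of large girth, and the other from the size of the cube. We expect that the first loss can be avoided by gluing along expanders.

\begin{conjecture}
There are $c>0$ and hypergraphs of arbitrarily large submodular width such that $\entw(\mc H)\le\subw(\mc H)/(\log\subw(\mc H))^{c}$.
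\end{conjecture}

\subsection{Bounded arity}

If all edges have at most $r$ elements, then $X\mapsto|X|/r$ is entropic and edge-dominated, while every edge-dominated polymatroid is at most $|X|$ on $X$. Hence $\subw(\mc H)\le r\cdot\entw(\mc H)$. Large edges are therefore necessary in Theorem~\ref{thrm:main}, and our results do not affect Marx's conjecture on treewidth. A constant gap for graphs is not excluded.

\begin{question}
Is there a graph whose entropic width is strictly smaller than its submodular width?
\end{question}

\subsection{Attaining the entropic width}

The algorithm of Theorem~\ref{thrm:algorithm} relies on the fact that the non-Shannon inequalities are applied only to sets of variables that are small enough to be searched exhaustively. We do not know how to use such an inequality when it involves the whole hypergraph.

\begin{question}
Can the existence of a solution be decided in time $f(\mc H)\cdot N^{O(\entw(\mc H))}$ for every hypergraph $\mc H$?
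\end{question}

\end{document}
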